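\documentclass[a4paper,10pt]{article}
\usepackage{a4wide,amssymb,amsmath,amsthm,enumerate}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Assumption}[Theorem]{Assumption}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\rim}{rim}
\DeclareMathOperator{\dist}{dist}

\title{Anderson localization for quantum percolation\\ on $\ZZ^d$ and on groups of polynomial growth}
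\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the adjacency operator of Bernoulli bond percolation on $\ZZ^d$ and, more generally, on Cayley graphs of polynomial growth. The first part of the paper constructs random tilings, adapted to a given energy, by finite sets on which the Dirichlet and the Neumann eigenvalue counts agree. These tilings take the place of the Wegner estimate and of the unique continuation principle, both of which fail for percolation. In the second part we use them to prove Anderson localization. For every $p\in(0,1)$, and thus throughout the supercritical phase, the spectrum near the upper edge is almost surely pure point, with a complete system of exponentially decaying eigenfunctions.
\end{abstract}

\section{Introduction}

This paper concerns the spectral type of the adjacency operator of a percolation graph. The argument has three parts.
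\begin{itemize}
\item For energies near the top of the spectrum, we tile the group by finite sets on which the eigenvalue counting function is exactly additive. The part left uncovered at a given scale has stretched exponentially small density (Theorems~\ref{thm:tiling} and~\ref{thm:uniform}).
\item We deduce that the density of states gives no mass to energies which are approximated extremely well by eigenvalues of finite graphs without being such eigenvalues (Corollary~\ref{cor:liouville}).
\item We prove Anderson localization (Theorem~\ref{thm:main}). On every Cayley graph of polynomial growth and for every $p\in(0,1)$, the spectrum near the upper edge is almost surely pure point, with a basis of exponentially decaying eigenfunctions. On $\ZZ^d$ this holds at both edges and in every dimension.
\end{itemize}

Quantum percolation goes back to {\sc de Gennes}, {\sc Lafore} and {\sc Millot} \cite{dGLM}. If all clusters are finite, the spectrum is pure point for trivial reasons, so the problem is to understand the infinite cluster. On lattices and amenable groups, rigorous work has mostly dealt with the integrated density of states (IDS). It has a dense set of jumps, which are caused by finitely supported eigenfunctions \cite{KE,CCFST,V,LV}. Its behavior at the spectral edges is studied in \cite{KM,MS,AV}, and on $\ZZ^2$ it has a continuous part in the supercritical phase \cite{BSV}. Our starting point is the work \cite{PS} of {\sc Pogorzelski} and {\sc Schwarzenberger}. They combine quasi tilings with the additivity of eigenvalue counts up to a boundary term, and approximate the IDS uniformly on all amenable Cayley graphs. Here we let the tiles depend on the configuration and on the energy, so that the boundary term disappears. This gives access to the eigenfunctions.

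The spectral type is better understood on trees. There {\sc Becker} and {\sc Oltman} \cite{BO} recently excluded absolutely continuous spectrum for $p$ slightly above $p_c$. On $\ZZ^d$ with $d\ge2$ and $p_c<p<1$, to our knowledge no interval of the spectrum was known to be pure point.

The obstacles are the following. The classical proofs of localization \cite{FS,vDK,AM} require some regularity of the law of the random variables. For Bernoulli potentials, localization was proved in dimension one by {\sc Carmona}, {\sc Klein} and {\sc Martinelli} \cite{CKM}. Near the spectral edge it was proved on $\RR^d$ by {\sc Bourgain} and {\sc Kenig} \cite{BK}, on $\ZZ^2$ by {\sc Ding} and {\sc Smart} \cite{DS}, and on $\ZZ^3$ by {\sc Li} and {\sc Zhang} \cite{LZ}. The last three works derive a Wegner estimate from quantitative unique continuation. For percolation, finitely supported eigenfunctions occur at a dense set of energies, and they violate both statements.

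We now describe the sections and the ideas they borrow. Section~2 introduces the \emph{defect} of a finite set, which is the difference between a Neumann and a Dirichlet eigenvalue count. It is subadditive, and it ignores eigenfunctions that do not reach the boundary of the set. The bracketing and the initial estimate are those familiar from the theory of Lifshitz tails, see \cite{K,KM}.

Section~3 contains the main new argument. If a set is surrounded by enough layers of defect zero, then resampling the adjacent edges lowers its defect with a probability that does not depend on its size. Keeping some random variables unexamined for later use is modeled on the free sites of \cite{BK}. Removing resonant eigenvalues one at a time is an idea of {\sc Imbrie} \cite{I}, who treated potentials with many values and used a lower bound on the tails of eigenfunctions. We need no such bound, because the influence of the resampled edges is only compared with the influence of edges further out.

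In Section~4 we iterate this lemma in a multiscale construction of the type introduced by {\sc Fr\"ohlich} and {\sc Spencer} \cite{FS}. Section~5 treats the IDS. It uses the integrality of the matrix entries, as in \cite{L,V}. Section~6 proves localization, with a final step that follows {\sc von Dreifus} and {\sc Klein} \cite{vDK}. A geometric lemma and two known facts are proved in the appendix, Section~7.

The energy interval we obtain is small. We make no claim about the bulk of the spectrum, about dynamical localization, or about amenable groups of faster growth.

\section{Preliminaries}

\begin{Assumption}\label{ass}
The group $G$ is infinite and is generated by a finite symmetric set $S$ with $\id\notin S$. There are integers $C_0,d\ge1$ such that balls in the word metric satisfy $|B_r|\le C_0r^d$ for all $r\ge1$. The parameter $p$ lies in $(0,1)$.
\end{Assumption}

This assumption is in force throughout. The Cayley graph $\Gamma$ has edges $[x,sx]$ and degree $\Delta=|S|\ge2$. We write $d_S$ for its metric, $B_r(x)$ for closed balls, $B_r=B_r(\id)$ and $|x|=d_S(x,\id)$. The words \emph{neighbor}, \emph{path} and \emph{connected} always refer to $\Gamma$.

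Each edge is open with probability $p$, independently of the others. Let $H=H_\omega$ be the adjacency operator of the open subgraph on $\ell^2(G)$, and let $H[U]$ be its restriction to a finite set $U$. An edge is \emph{inside} $U$ if both its endpoints lie in $U$. All functions are real valued. For a symmetric matrix $M$, let $\nu(M)$ be the number of its negative eigenvalues.

We fix a large integer $\ell$, to be specified in Section~4, and put
\[
\eta:=\frac1{9C_0\ell^{d+1}},\qquad I:=[\Delta-\eta,\Delta].
\]
For a finite set $U$ define
\[
\partial U:=\{x\in U: d_S(x,G\setminus U)=1\},\qquad \rim U:=\{x\in U: d_S(x,G\setminus U)\le2\},\qquad U^\circ:=U\setminus\rim U.
\]
The \emph{wall edges} of $U$ are the edges with an endpoint in $\partial U$. They have no endpoint in $U^\circ$. Let $D_U$ be multiplication by the number of neighbors outside $U$. For an energy $E$ set
\[
H^+[U]:=H[U]+D_U+\eta\one_{\rim U},\qquad N_U:=E-H^+[U],\qquad M_U:=E-H[U^\circ].
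\]
Let $\cE$ be the countable set consisting of the endpoints of $I$ and the eigenvalues of all matrices $H_\omega[U]$ and $H^+_\omega[U]$, for all $\omega$ and $U$. Energies in $I\setminus\cE$ are called \emph{generic}.

\begin{Definition}
Let $E$ be generic. The \emph{defect} of $U$ is $n(U):=\nu(N_U)-\nu(M_U)$. The set $U$ is \emph{sealed} if $n(U)=0$ in every configuration that differs from $\omega$ only on wall edges of $U$.
\end{Definition}

Whether $U$ is sealed depends only on the edges inside $U$ that are not wall edges. Let $K_U$ be the Schur complement of $M_U$ in $E-H[U]$. It is a matrix on $\rim U$, and its rows indexed by $\partial U$ are those of $E-H[U]$. Inertia is additive under Schur complements, so
\begin{equation}\label{eq:schur}
n(U)=\nu(K_U-D_U-\eta).
\end{equation}
In particular $0\le n(U)\le|U|$. Since $E$ is generic, $n(U)=0$ means that $K_U-D_U-\eta$ is positive definite.

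\begin{Lemma}\label{la:bracket}
Let $U$ be the disjoint union of finite sets $U_i$, and put $Z=\bigcup_i\rim U_i$.
\begin{enumerate}[(i)]
\item The matrix $N_U-\bigoplus_iN_{U_i}$ is supported on $Z\times Z$ and is at least $\eta\one_{Z\setminus\rim U}$. The matrix $\bigoplus_iM_{U_i}$ is a principal submatrix of $M_U$.
\item $n(U)\le\sum_in(U_i)$.
\item If all $U_i$ are sealed, then $U$ is sealed. A set is sealed if and only if its connected components are sealed.
\end{enumerate}
\end{Lemma}

\begin{proof}
We have $\rim U\subseteq Z$. The quadratic form of $N_U-\bigoplus_iN_{U_i}-\eta\one_{Z\setminus\rim U}$ is a sum over the edges $[x,y]$ joining different pieces. An open edge contributes $(\psi(x)-\psi(y))^2$ and a closed edge contributes $\psi(x)^2+\psi(y)^2$. The sets $U_i^\circ$ lie in $U^\circ$ and are pairwise non-adjacent. This proves (i), and (ii) follows by the min-max principle. A wall edge of $U$ that lies inside $U_i$ is a wall edge of $U_i$, which gives the first part of (iii). For the second part, note that $N_U$ and $M_U$ are the direct sums of the corresponding matrices of the components.
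\end{proof}

Choose a maximal set $X\subseteq G$ whose points have mutual distances greater than $\ell$, and enumerate it. Assign each vertex to its nearest point of $X$, breaking ties by the enumeration. The resulting sets are called \emph{blocks}. The block of $x\in X$ lies between $B_{\lfloor\ell/2\rfloor}(x)$ and $B_\ell(x)$, and it contains every geodesic from any of its vertices to $x$. A block $Q$ is \emph{good} if some edge inside $Q^\circ$ is closed, and \emph{bad} otherwise.

\begin{Lemma}\label{la:initial}
A block is bad with probability at most $p^{\ell/2-3}$. Good blocks are sealed at every generic energy.
\end{Lemma}

\begin{proof}
The set $Q^\circ$ contains a geodesic with at least $\ell/2-3$ edges, which gives the first claim. Let $Q$ be good, with arbitrary states of its wall edges. Summing over edges inside $Q$, we have
\[
\ip{\psi}{(\Delta-H[Q]-D_Q)\psi}=\sum_{[x,y]\text{ open}}(\psi(x)-\psi(y))^2+\sum_{[x,y]\text{ closed}}(\psi(x)^2+\psi(y)^2).
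\]
Every $z\in Q$ is joined inside $Q$, by an open path of length at most $2\ell$, to an endpoint of a closed edge inside $Q$. By the Cauchy--Schwarz inequality, $\psi(z)^2$ is at most $2\ell+1$ times the right-hand side. As $(2\ell+1)|Q|\le1/(3\eta)$, we obtain $\Delta-H[Q]-D_Q\ge3\eta$. Hence $N_Q\ge\eta$ and $n(Q)=0$.
\end{proof}

\section{The sealing lemma}

In this section the generic energy $E$ is fixed.

\begin{Definition}
A \emph{collar} of depth $m$ around a finite set $U=W_0$ is a sequence of sealed sets $W_1,\dots,W_m$ such that $W_0,\dots,W_m$ are disjoint and the sets $U_j:=W_0\cup\dots\cup W_j$ have the following property: for $j<m$, every neighbor of a vertex of $U_j$ lies in $U_{j+1}$.
\end{Definition}

Let $Y$ be the set of vertices outside $U$ that have a neighbor in $U$. We call an edge with an endpoint in $Y$ a \emph{$Y$-edge}. The $Y$-edges are wall edges of $W_1$, and none of them is inside any other $W_j$. Changing their states therefore affects neither $n(U)$ nor the collar property.

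\begin{Lemma}\label{la:seal}
Let $n(U)\ge1$ and let $W_1,\dots,W_m$ be a collar around $U$, where $m=2h+4$ and
\begin{equation}\label{eq:depth}
\theta^h|Y|\le\Bigl(\frac{\eta}{2\Delta}\Bigr)^8,\qquad\theta:=\Bigl(1+\frac{2\eta}{\Delta}\Bigr)^{-1}.
\end{equation}
Resample the $Y$-edges and keep all other edges fixed. Then $n(U_m)\le n(U)$, and the inequality is strict with probability at least
\[
c:=\frac{a^\Delta\eta^4}{48\Delta^4},\qquad a:=\min\{p,1-p\}.
\]
\end{Lemma}

\begin{proof}
Put $n=n(U)$. Lemma~\ref{la:bracket} gives $n(U_m)\le n$. Let $\cA$ be the event that $n(U_m)=n$. We bound its probability in five steps.

\begin{enumerate}[(1)]
\item \emph{Reduction to one real function.} Let $Z=\bigcup_{j=0}^m\rim W_j$ and $Z'=Z\setminus\rim U_m$. Since $\rim U_m\subseteq W_{m-1}\cup W_m$, the set $Z'$ contains $\rim W_j$ for $j\le m-2$. It also contains all neighbors of vertices of $Y$. Let $K$ be the Schur complement of $\bigoplus_jM_{W_j}$ in $N_{U_m}$, which is a matrix on $Z$. Additivity of inertia gives
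\begin{equation}\label{eq:index}
n(U_m)=\nu(K)-\nu(K[Z']),
\end{equation}
and Lemma~\ref{la:bracket}(i) gives
\[
K\ge\bigoplus_{j=0}^m(K_{W_j}-D_{W_j}-\eta)+\eta\one_{Z'}.
\]
The summands with $j\ge1$ are positive definite. By \eqref{eq:schur} there are vectors $v_1,\dots,v_n$ on $\rim U$, depending only on the edges inside $U$, such that $K_U-D_U-\eta+\sum_iv_iv_i^T\ge0$. Hence, for all states of the $Y$-edges,
\begin{equation}\label{eq:pos}
\tilde K:=K+\sum_{i=1}^nv_iv_i^T\quad\text{is positive definite and satisfies}\quad\tilde K\ge\eta\one_{Z'}.
\end{equation}
Write $v=v_1$ and define
\[
\psi:=\tilde K^{-1}v,\qquad f:=\ip v\psi,\qquad\sigma_y:=\sum_{x\text{ neighbor of }y}\psi(x)^2\quad(y\in Y),\qquad\sigma:=\sum_{y\in Y}\sigma_y.
\]
For every vector $\chi$ on $Z$ we have
\begin{equation}\label{eq:var}
\Phi(\psi+\chi)=f-\ip{\chi}{\tilde K\chi},\qquad\text{where}\quad\Phi(\varphi):=2\ip v\varphi-\ip{\varphi}{\tilde K\varphi}.
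\end{equation}
In particular $f=\max\Phi$. For $y\in Y$, the row of $\tilde K$ indexed by $y$ is that of $E-H$, and $v(y)=0$. So $E\psi(y)$ is the sum of $\psi$ over the open neighbors of $y$. Since $E^2\ge\Delta$, it follows that
\begin{equation}\label{eq:center}
\psi(y)^2\le\sigma_y.
\end{equation}

\item \emph{On $\cA$ the value of $f$ is very close to one.} We claim that on $\cA$
\begin{equation}\label{eq:close}
0<f-1\le\delta\sigma,\qquad\delta:=\Delta^2\theta^h/\eta.
\end{equation}
By \eqref{eq:pos} we have $\nu(K)\le n$. So on $\cA$, \eqref{eq:index} forces $\nu(K)=n$ and $\nu(K[Z'])=0$. The first identity shows that $\tilde K-vv^T=K+\sum_{i\ge2}v_iv_i^T$ has a negative eigenvalue. As $\ip v\varphi^2\le f\ip{\varphi}{\tilde K\varphi}$ for all $\varphi$, this implies $f>1$. The second identity shows that every $\varphi$ supported in $Z'$ satisfies $\ip{\varphi}{\tilde K\varphi}\ge\ip v\varphi^2$, and hence $\Phi(\varphi)\le1$.

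For $0\le j\le m-2$ let $\chi_j$ be the restriction of $\psi$ to $Z\setminus U_j$. Since $\ip{\chi_j}{\tilde K\psi}=\ip{\chi_j}{v}=0$, we have
\[
c_j:=\ip{\chi_j}{\tilde K\chi_j}=-\ip{\chi_j}{\tilde K(\psi-\chi_j)}=\sum_{\substack{x\in W_j,\ y\in W_{j+1}\\ [x,y]\text{ open}}}\psi(x)\psi(y).
\]
The vector $\psi-\chi_j$ is supported in $Z'$. Thus \eqref{eq:var} yields $f-1\le c_j$.

Put $a_j=\sum_{x\in\rim W_j}\psi(x)^2$ and $t_j=\sum_{j<i\le m-2}a_i$. By \eqref{eq:pos} and the formula for $c_j$,
\[
\eta t_j\le c_j\le\tfrac\Delta2(a_j+a_{j+1}).
\]
For $1\le j\le m-3$ this gives $\eta t_{j+1}\le\frac\Delta2(t_{j-1}-t_{j+1})$, that is, $t_{j+1}\le\theta t_{j-1}$. Therefore
\[
f-1\le c_{2h+1}\le\tfrac\Delta2t_{2h}\le\tfrac\Delta2\theta^ht_0\le\tfrac{\Delta}{2\eta}\theta^hc_0.
\]
Finally $c_0\le\sum_{y\in Y}|\psi(y)|\sqrt{\Delta\sigma_y}\le\sqrt\Delta\,\sigma$ by \eqref{eq:center}. This proves \eqref{eq:close}.

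\item \emph{Stability.} Suppose that $\omega$ and $\omega'$ differ only on edges at one vertex $y\in Y$, and mark objects belonging to $\omega'$ by a prime. We claim that
\begin{equation}\label{eq:stable}
\sigma_y'\le\Theta\sigma_y\quad\text{and}\quad\sigma'\le\Theta\sigma,\qquad\Theta:=4\Delta^2/\eta^2.
\end{equation}
We have $\tilde K'=\tilde K-V$, where $V=H'-H$ is supported on the edges at $y$ and has norm at most $\sqrt\Delta$. Hence $u:=\psi'-\psi$ solves $\tilde K'u=V\psi$. The right-hand side is supported in $Z'$, and its norm is at most $\sqrt{2\Delta\sigma_y}$ by \eqref{eq:center}. Now \eqref{eq:pos} gives $\eta\|\one_{Z'}u\|^2\le\ip{u}{V\psi}$, so that $\|\one_{Z'}u\|\le\sqrt{2\Delta\sigma_y}/\eta$. Each vertex has $\Delta$ neighbors, and the triangle inequality gives
\[
\sqrt{\sigma_y'}\le\bigl(1+\sqrt{2\Delta}/\eta\bigr)\sqrt{\sigma_y},\qquad\sqrt{\sigma'}\le\bigl(1+\sqrt2\,\Delta/\eta\bigr)\sqrt\sigma.
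\]
This implies \eqref{eq:stable}.

\item \emph{Leaving $\cA$ by a local change.} Let $\omega\in\cA$. Then $\sigma(\omega)>0$ by \eqref{eq:close}. Call $y\in Y$ \emph{heavy} if $\sigma_y(\omega)\ge\sigma(\omega)/(2|Y|)$. We show that for heavy $y$, some change of the edges at $y$ leads out of $\cA$.

Let $\omega^0$ arise from $\omega$ by closing all edges at $y$, and let $\psi^0$ be the associated vector. Then $\psi^0(y)=0$. Choose a neighbor $x$ of $y$ with $\psi^0(x)^2\ge\sigma_y(\omega^0)/\Delta$, and let $\omega^1$ arise from $\omega^0$ by opening $[x,y]$. By \eqref{eq:var}, the functional $\Phi$ of $\omega^1$ takes the value $f(\omega^0)-Et^2+2t\psi^0(x)$ at the vector $\psi^0+t\one_{\{y\}}$. Taking $t=\psi^0(x)/E$ and using $E\le\Delta$ and \eqref{eq:stable}, we find
\[
f(\omega^1)-f(\omega^0)\ge\frac{\psi^0(x)^2}{E}\ge\frac{\sigma_y(\omega)}{\Theta\Delta^2}\ge\frac{\sigma(\omega)}{2|Y|\Theta\Delta^2}.
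\]
If both $\omega^0$ and $\omega^1$ were in $\cA$, then \eqref{eq:close} and \eqref{eq:stable} would bound the left-hand side by $\delta\Theta\sigma(\omega)$. This would give $1\le2\delta|Y|\Theta^2\Delta^2=32\Delta^8\theta^h|Y|/\eta^5$, contradicting \eqref{eq:depth}.

\item \emph{Counting.} Put $w_y=\sigma_y/\sigma$, with $w_y=0$ if $\sigma=0$. Then $\sum_yw_y\le1$, and on $\cA$ the heavy vertices have total weight at least $1/2$.

Fix $y$ and condition on all edges that are not at $y$. Suppose that one of the remaining configurations lies in $\cA$ and has $y$ heavy. By step (4), another one, say $\omega'$, lies outside $\cA$. Its conditional probability is at least $a^\Delta$, and \eqref{eq:stable} shows that $w_y\le\Theta^2w_y(\omega')$ on all these configurations. Consequently
\[
\EE\bigl(\one_{\cA}\one_{\{y\text{ heavy}\}}w_y\bigr)\le\Theta^2a^{-\Delta}\,\EE\bigl(\one_{\cA^c}w_y\bigr).
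\]
Summing over $y$ gives $\frac12\PP(\cA)\le\Theta^2a^{-\Delta}\PP(\cA^c)$. Hence $\PP(\cA^c)\ge a^\Delta/(3\Theta^2)=c$. \qedhere
\end{enumerate}
\end{proof}

\section{Tiling theorems}

Define scales by
\[
L_0:=\ell^{10(d+1)},\qquad L_{k+1}:=L_k^\alpha,\qquad\alpha:=d+9.
\]
Then $1/\eta=9C_0L_0^{1/10}$, and $c\ge L_0^{-1/2}$ for large $\ell$. The numerical inequalities in this section and in the proof of Lemma~\ref{la:cross} hold for all $k$ once $\ell$ is large enough, depending only on $G$, $S$ and $p$. We fix such an $\ell$.

For a generic energy $E$ we construct sets $F_k=F_k(E)\subseteq G$ and partitions $\cP_k=\cP_k(E)$ of $G\setminus F_k$. The members of $\cP_k$ are called \emph{cells}. They will be connected, sealed and of diameter at most $L_k$. Let $F_0$ be the union of the bad blocks, and let $\cP_0$ consist of the good blocks.

To pass from stage $k$ to stage $k+1$, write
\[
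L=L_k,\qquad\tau=L^{d+2},\qquad m=2L+4,\qquad\rho=4L^{d+4},\qquad s=L^{d+7}.
\]
Link two points of $F_k$ if their distance is at most $s$, and call the resulting classes \emph{groups of stage $k$}. Such a group $C$ is \emph{small} if it does not contain $L$ points at mutual distances greater than $2L$. A small group is covered by fewer than $L$ balls of radius $2L$. So it has diameter at most $2Ls$ and at most $C_02^dL^{d+1}$ elements.

For a small group $C$ put $C_0^*=C$. Let $W_j$ be the union of the cells outside $C_{j-1}^*$ that are adjacent to $C_{j-1}^*$, and put $C_j^*=C_{j-1}^*\cup W_j$. The \emph{hull} of $C$ is $\hat C:=C^*_{\tau m+1}$. It lies within distance $(\tau m+1)(L+1)\le3L^{d+4}$ of $C$, so no other point of $F_k$ is met. By Lemma~\ref{la:bracket}(iii), the sets $W_j$ form a collar around $C$. Moreover,
\begin{equation}\label{eq:hull}
\begin{gathered}
\text{each hull is covered by fewer than $L$ balls of radius $\rho$ and has diameter at most $L_{k+1}$,}\\
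\text{and distinct hulls are at distance greater than $s/2$.}
\end{gathered}
\end{equation}
Let $F_{k+1}$ be the union of the groups that are not small and of the hulls that are not sealed. Let $\cP_{k+1}$ consist of the connected components of the sealed hulls, together with the cells of $\cP_k$ that lie in no hull. By the \emph{data of stage $k$ at $x$} we mean the information whether $x\in F_k$ and, if not, the cell containing $x$.

\begin{Lemma}\label{la:local}
The construction has the following properties.
\begin{enumerate}[(i)]
\item If $x$ lies in a group of stage $k$ that is not small, then $B_{3Ls}(x)$ contains $L$ points of $F_k$ at mutual distances greater than $2L$.
\item The data of stage $k$ on $B_{4Ls}(x)$ determine whether $x$ lies in a hull, and if so, the hull. Together with the information whether this hull is sealed, they determine the data of stage $k+1$ at $x$.
\item The data of stage $k$ at $x$ depend only on the edges inside $B_{L_k}(x)$.
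\item Changing the states of finitely many wall edges of cells of $\cP_k$ does not change $F_j$ or $\cP_j$ for $j\le k$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For $z\in F_k$, consider the points of $F_k$ that can be reached from $z$ by links within $B_{3Ls}(z)$. If they do not include $L$ points at mutual distances greater than $2L$, then they form a set of diameter at most $2Ls$. In that case they form the whole group of $z$. This proves (i). It also shows that $F_k\cap B_{3Ls}(z)$ determines whether the group of $z$ is small, and determines the group if it is. Now (ii) follows, and (iii) follows by induction because $4Ls+L\le L_{k+1}$.

For (iv), note that each cell of $\cP_j$ and each connected subset of $F_j$ is contained either in a cell of $\cP_{j+1}$ or in $F_{j+1}$. Let $Q$ be a block, or a component of a hull formed before stage $k$. It follows that $Q$ lies in a cell of $\cP_k$ or in $F_k$. Suppose that an edge inside $Q$ has an endpoint $z\in\partial R$ with $R\in\cP_k$. Then $Q\subseteq R$, so $z\in\partial Q$ and the edge is a wall edge of $Q$. The construction examines $\omega$ only to decide whether blocks are good and whether hulls are sealed, and these decisions ignore wall edges. Induction on $j$ gives (iv).
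\end{proof}

Let $q_k$ be the supremum of $\PP(x\in F_k(E))$ over all $x\in G$ and all generic $E$.

\begin{Theorem}\label{thm:tiling}
For all $k\ge0$ we have $q_{k+1}\le2e^{-L_k}$.
\end{Theorem}

\begin{proof}
Fix $E$ and finite sets $C,W_1,\dots,W_{\tau m+1}$. Condition on the event that $C$ is a small group of stage $k$ with these layers. We first show that its hull is sealed with conditional probability at least $1-e^{-L}$.

For $0\le t<\tau$, let $Y_t$ be the set of vertices outside $C^*_{tm}$ with a neighbor in $C^*_{tm}$. The families of $Y_t$-edges are disjoint and consist of wall edges of cells of $\cP_k$. By Lemma~\ref{la:local}(iv), the conditioning event does not depend on these edges. Given all other edges, they are therefore independent and open with probability $p$.

Put $n_t=n(C^*_{tm})$. This number does not depend on the $Y_{t'}$-edges with $t'\ge t$. We apply Lemma~\ref{la:seal} to $U=C^*_{tm}$ with $h=L$. Condition \eqref{eq:depth} holds because $\theta^L\le e^{-\eta L/\Delta}$, while $|Y_t|\le LC_0\rho^d$ and $1/\eta\le9C_0L^{1/10}$. So $n_{t+1}\le n_t$. If $n_t\ge1$, then the inequality is strict with probability at least $c$, conditionally on the edges of the earlier families. We have $n_0\le|C|\le c\tau/2$, since $c\tau\ge L^{d+3/2}$. Comparison with a binomial variable and the Chernoff bound show that $n_\tau>0$ has probability at most $e^{-c\tau/8}\le e^{-L}$.

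If $n_\tau=0$, then $\hat C=C^*_{\tau m}\cup W_{\tau m+1}$ is sealed. Indeed, $\partial\hat C\subseteq W_{\tau m+1}$. So no wall edge of $\hat C$ is inside $C^*_{\tau m}$, and those inside $W_{\tau m+1}$ are wall edges of that set. Lemma~\ref{la:bracket}(ii) now applies to every state of the wall edges of $\hat C$.

A given vertex lies in at most one hull, so it lies in an unsealed hull with probability at most $e^{-L}$. By Lemma~\ref{la:local}(iii), the events $\{z\in F_k\}$ are independent for points $z$ at mutual distances greater than $2L$. With part (i) of that lemma we arrive at
\[
q_{k+1}\le\bigl(C_0L^{d\alpha}q_k\bigr)^L+e^{-L}.
\]
If $q_k\le L_k^{-d\alpha-1}$, it follows that $q_{k+1}\le2e^{-L_k}\le L_{k+1}^{-d\alpha-1}$. The hypothesis holds for $k=0$ by Lemma~\ref{la:initial}, and induction completes the proof.
\end{proof}

The next theorem treats all generic energies at once. Put $r_k:=L_k^{d+d\alpha^2+1}$.

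\begin{Theorem}\label{thm:uniform}
Almost surely there is $k_0$ such that for all $k\ge k_0$ and all generic $E$, the set $F_k(E)\cap B_{8r_{k+1}}$ has diameter at most $2L_k$.
\end{Theorem}

\begin{proof}
Fix $\omega$ and $x$. We claim that $I$ can be cut, at points of $\cE$, into at most $J_k:=(3|B_{2L_k}|^2)^k$ intervals, on each of which the statement $x\in F_k(E)$ holds for all generic $E$ or for none.

A given set $U$ is sealed if and only if $\nu(M_U)$ equals the maximum of $\nu(N_U)$ over all states of the wall edges. Both quantities are monotone in $E$ and take values in $\{0,\dots,|U|\}$. So the answer changes at no more than $2|U|$ energies, all of which lie in $\cE$.

For $j\le k$ let $A_j$ be the ball around $x$ of radius $L_{j+1}+\dots+L_k\le2L_k$. The data of stage $0$ do not depend on $E$. Consider an interval on which the data of stage $j<k$ on $A_j$ are constant. By Lemma~\ref{la:local}(ii), the hulls meeting $A_{j+1}$ are constant on it. There are at most $|B_{2L_k}|$ of them, each with at most $|B_{2L_k}|$ elements. After cutting the interval into at most $3|B_{2L_k}|^2$ pieces, the data of stage $j+1$ on $A_{j+1}$ are constant on each piece. This proves the claim.

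Call an open subinterval of $I$ \emph{critical for $x$} if it is maximal with the property that $x\in F_k(E)$ for all generic $E$ in it. There are at most $J_k$ critical intervals. They depend only on the edges inside $B_{L_k}(x)$, and they contain every generic $E$ with $x\in F_k(E)$.

Let $d_S(x,x')>2L_k$, and suppose that $x,x'\in F_k(E)$ for some generic $E$. Then a critical interval for $x$ meets one for $x'$. Let $b$ be the larger of the two left endpoints, and say that it belongs to $x$. Then $x'\in F_k(E')$ for all generic $E'>b$ close enough to $b$. Given the edges inside $B_{L_k}(x)$, there are at most $J_k$ candidates for $b$. For each of them this event has probability at most $q_k$, by independence and by Fatou's lemma along a sequence of generic energies decreasing to $b$. Hence
\[
\PP\bigl(x,x'\in F_k(E)\text{ for some generic }E\bigr)\le2J_kq_k.
\]
We have $\log J_k=O((\log L_k)^2)$ and, for $k\ge1$, $q_k\le2\exp(-L_k^{1/\alpha})$. So $\sum_k|B_{8r_{k+1}}|^2J_kq_k$ is finite, and the Borel--Cantelli lemma proves the theorem.
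\end{proof}

Large cells are so sparse that they shorten distances by no more than a constant factor.

\begin{Lemma}\label{la:cross}
A path in $G\setminus F_k$ whose endpoints are at distance $r$ has at least $r/(4\ell)-L_k$ edges joining different cells of $\cP_k$.
\end{Lemma}

The proof is given in the appendix.

\section{Integrated density of states}

The density of states is the probability measure
\[
\mu(A):=\EE\,\ip{\one_{\{\id\}}}{\one_A(H)\one_{\{\id\}}},
\]
and the IDS is its distribution function. The group $G$ has polynomial growth and therefore has a F{\o}lner sequence $(\Lambda_j)$. The expected normalized eigenvalue counting measures of $H[\Lambda_j]$ converge weakly to $\mu$, as one sees by comparing moments. We do not need the stronger uniform convergence established in \cite{LV,PS}. Put $V_k:=|B_{L_k}|$, so that cells of $\cP_k$ have at most $V_k$ elements.

\begin{Proposition}\label{prop:ids}
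Let $J\subseteq I$ be an open interval that contains no eigenvalue of any matrix $H^+_\omega[R]$ with $|R|\le V_k$. Then $\mu(J)\le q_k$.
\end{Proposition}

\begin{proof}
Take generic energies $E_1<E_2$ in $J$. Let $\Lambda_j'$ be the union of the cells $R\in\cP_k(E_2)$ contained in $\Lambda_j$. We use Lemma~\ref{la:bracket}(i), the hypothesis on $J$, and the fact that the cells are sealed at $E_2$, to obtain
\begin{align*}
\nu(E_1-H[\Lambda_j'])&\le\sum_R\nu(E_1-H^+[R])=\sum_R\nu(E_2-H^+[R])\\
&=\sum_R\nu(E_2-H[R^\circ])\le\nu(E_2-H[\Lambda_j']).
\end{align*}
So $H[\Lambda_j']$ has no eigenvalue in $(E_1,E_2)$. By interlacing, $H[\Lambda_j]$ has at most $|\Lambda_j\setminus\Lambda_j'|$ eigenvalues there. A point of $\Lambda_j\setminus\Lambda_j'$ lies in $F_k(E_2)$ or within distance $L_k$ of $G\setminus\Lambda_j$. Hence $\EE|\Lambda_j\setminus\Lambda_j'|\le(q_k+o(1))|\Lambda_j|$, and weak convergence gives $\mu((E_1,E_2))\le q_k$. Now let $(E_1,E_2)$ exhaust $J$.
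\end{proof}

Let $\cE_k\subseteq\cE$ be the set of eigenvalues of all matrices $H_\omega[U]$ with $|U|\le V_k$. These are eigenvalues of connected subgraphs of $\Gamma$ with at most $V_k$ vertices. Counting such subgraphs up to translation gives $|\cE_k|\le e^{C_1V_k}$, where $C_1$ depends only on $\Delta$. Define
\[
\delta_k:=\Bigl(\frac{\eta}{2\Delta+1}\Bigr)^{V_kV_{k+2}},\qquad\cL:=\{E\in I\setminus\cE:\dist(E,\cE_k)<\delta_k\text{ for infinitely many }k\}.
\]
By the choice of $r_k$ we have
\begin{equation}\label{eq:delta}
\log(1/\delta_k)=O\bigl(L_k^{d+d\alpha^2}\bigr)=o(r_k).
\end{equation}

\begin{Corollary}\label{cor:liouville}
We have $\mu(\cL)=0$. Hence $\one_{\cL}(H_\omega)=0$ almost surely.
\end{Corollary}

\begin{proof}
Let $\lambda\in\cE_k$, and let $\lambda'\ne\lambda$ be an eigenvalue of some $H^+_\omega[R]$ with $|R|\le V_{k+2}$. Since $1/\eta$ is an integer, $\lambda/\eta$ and $\lambda'/\eta$ are eigenvalues of symmetric integer matrices, of norms at most $\Delta/\eta$ and $(\Delta+1)/\eta$. So $(\lambda-\lambda')/\eta$ is a nonzero algebraic integer of degree at most $V_kV_{k+2}$, and its conjugates have modulus at most $(2\Delta+1)/\eta$. The product of the conjugates is a nonzero integer, which gives $|\lambda-\lambda'|\ge\delta_k$.

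Proposition~\ref{prop:ids} therefore applies at stage $k+2$ to the intersections of $(\lambda-\delta_k,\lambda)$ and $(\lambda,\lambda+\delta_k)$ with the interior of $I$. With Theorem~\ref{thm:tiling} we get
\[
\mu\bigl(\{E\in I\setminus\cE:\dist(E,\cE_k)<\delta_k\}\bigr)\le2|\cE_k|\,q_{k+2}\le4e^{C_1V_k-L_{k+1}}.
\]
This is summable because $V_k\le C_0L_k^d$ and $L_{k+1}=L_k^{d+9}$. So $\mu(\cL)=0$. By translation invariance, all diagonal entries of the projection $\one_{\cL}(H_\omega)$ vanish almost surely.
\end{proof}

\section{Anderson localization}

Put $\gamma:=\log(1+\eta/\Delta)/(64\ell)$. Like $\eta$, this number depends only on $G$, $S$ and $p$.

\begin{Theorem}\label{thm:main}
Assume~\ref{ass}. Almost surely, $H_\omega$ has pure point spectrum in $I=[\Delta-\eta,\Delta]$. The range of $\one_I(H_\omega)$ has an orthonormal basis of eigenfunctions, each of which satisfies
\[
|\psi(x)|\le C_\psi e^{-\gamma|x|}\qquad(x\in G)
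\]
with a finite constant $C_\psi$.
\end{Theorem}

The proof needs a deterministic decay estimate and two known facts. A \emph{solution} at energy $E$ is a function $\psi:G\to\RR$ with $H\psi=E\psi$ pointwise.

\begin{Lemma}\label{la:decay}
Let $\psi$ be a solution at a generic energy $E$. If $r\ge16\ell L_k$ and $B_r(x)\cap F_k(E)=\emptyset$, then
\[
|\psi(x)|\le\Bigl(1+\frac{\Delta}{\dist(E,\cE_k)}\Bigr)e^{-4\gamma r}\,\|\one_{B_r(x)}\psi\|.
\]
\end{Lemma}

\begin{proof}
Let $W_0=U_0$ be the cell of $x$. Let $W_j$ be the union of the cells outside $U_{j-1}$ that are adjacent to $U_{j-1}$, and put $U_j=U_{j-1}\cup W_j$. Each point of $U_j$ is reached from $x$ by a path in $U_j$ that changes cell at most $j$ times. By Lemma~\ref{la:cross}, its distance from $x$ is at most $4\ell(j+L_k)$. This is less than $r$ for $j\le j_*:=\lceil r/(8\ell)\rceil$. By induction, $U_{j_*}\subseteq B_r(x)$ and $W_1,\dots,W_{j_*}$ is a collar around $W_0$.

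Put $a_j=\|\one_{\rim W_j}\psi\|^2$. We use that $W_j$ is sealed, and then eliminate the values on $W_j^\circ$ from the equation $H\psi=E\psi$ on $W_j$. This gives
\[
\eta a_j+\ip{\psi}{D_{W_j}\psi}\le\ip{\one_{\rim W_j}\psi}{K_{W_j}\one_{\rim W_j}\psi}=\sum_{\substack{y\in W_j,\ z\notin W_j\\ [y,z]\text{ open}}}\psi(y)\psi(z).
\]
Sum these inequalities over $j\le i$, where $i<j_*$. An edge $[y,z]$ between two of the layers $W_0,\dots,W_i$ contributes $\psi(y)^2+\psi(z)^2$ on the left, and no more than that on the right. An edge from $y\in W_i$ to $z\in W_{i+1}$ contributes $\psi(y)^2$ on the left, and at most $\psi(y)^2+\psi(z)^2$ on the right. Hence
\[
\eta(a_0+\dots+a_i)\le\Delta a_{i+1}.
\]
So the partial sums grow by a factor of at least $1+\eta/\Delta$ in each step, and
\[
a_0\le(1+\eta/\Delta)^{-j_*}\|\one_{B_r(x)}\psi\|^2\le e^{-8\gamma r}\|\one_{B_r(x)}\psi\|^2.
\]
On $W_0^\circ$ we have $\psi=M_{W_0}^{-1}\one_{W_0^\circ}H\one_{\rim W_0}\psi$, and $\|M_{W_0}^{-1}\|\le1/\dist(E,\cE_k)$. The claim follows.
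\end{proof}

Part (i) of the next lemma is the generalized eigenfunction expansion, see \cite{K}. For part (ii) see \cite{V,LV}. We recall the short proofs in the appendix.

\begin{Lemma}\label{la:known}
\begin{enumerate}[(i)]
\item For every $\omega$ there is a Borel set $A$ with $\one_A(H_\omega)=\one$ such that each $E\in A$ admits a nonzero polynomially bounded solution.
\item For each fixed $E$, almost surely $\ker(H_\omega-E)$ is the closed span of its finitely supported elements.
\end{enumerate}
\end{Lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $\omega$ for which the conclusions of Theorem~\ref{thm:uniform} and Corollary~\ref{cor:liouville} hold, and for which Lemma~\ref{la:known}(ii) holds at all energies in the countable set $\cE$. Let $E\in I\setminus(\cE\cup\cL)$, and let $\psi\ne0$ be a polynomially bounded solution at $E$. We show that $\psi$ decays at rate $\gamma$.

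For large $k$ we have $\dist(E,\cE_k)\ge\delta_k$. Lemma~\ref{la:decay} and \eqref{eq:delta} then give, for all large $k$,
\begin{equation}\label{eq:small}
|\psi(x)|\le e^{-3\gamma r}\qquad\text{whenever }r\ge r_k,\quad|x|\le3r\quad\text{and}\quad B_r(x)\cap F_k(E)=\emptyset.
\end{equation}
Choose $x_0$ with $\psi(x_0)\ne0$. By \eqref{eq:small}, the ball $B_{r_k}(x_0)$ meets $F_k(E)$ for all large $k$. Theorem~\ref{thm:uniform} then implies
\[
F_k(E)\cap B_{8r_{k+1}}\subseteq B_{2r_k}\qquad\text{for all large }k.
\]
If $5r_k\le|x|\le5r_{k+1}$ and $r=\lfloor|x|/2\rfloor$, then $B_r(x)\subseteq B_{8r_{k+1}}\setminus B_{2r_k}$. So \eqref{eq:small} applies and yields $|\psi(x)|\le e^{-\gamma|x|}$. This covers all but finitely many $x$.

In particular $\psi\in\ell^2(G)$. Thus, with $A$ as in Lemma~\ref{la:known}(i), every energy in $(A\cap I)\setminus(\cE\cup\cL)$ is an eigenvalue. There are only countably many eigenvalues, $\cE$ is countable, and $\one_{\cL}(H_\omega)=0$. Hence the spectrum in $I$ is pure point, and no eigenvalue lies in $\cL$.

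Eigenfunctions with eigenvalue in $I\setminus\cE$ are bounded solutions, so they decay as claimed. For an eigenvalue in $\cE$, Lemma~\ref{la:known}(ii) and the Gram--Schmidt process provide an orthonormal basis of the eigenspace that consists of finitely supported functions.
\end{proof}

\begin{Corollary}
Consider bond percolation on the nearest neighbor lattice $\ZZ^d$ with $d\ge2$ and $p_c<p<1$. There is $\eta>0$ such that the following holds almost surely. The adjacency operator of the infinite cluster has spectrum $[-2d,2d]$. In $[-2d,-2d+\eta]\cup[2d-\eta,2d]$ this spectrum is dense pure point, with a complete system of exponentially decaying eigenfunctions.
\end{Corollary}

\begin{proof}
Any given cube is fully open and connected to infinity with positive probability, by the Harris inequality. By ergodicity, the infinite cluster contains fully open cubes of every size. Approximate eigenfunctions of the full lattice, supported in these cubes, show that its spectrum is $[-2d,2d]$. The operator $H_\omega$ is the direct sum of its restrictions to the clusters, so Theorem~\ref{thm:main} applies to the infinite cluster. Multiplication by $(-1)^{x_1+\dots+x_d}$ conjugates $H_\omega$ to $-H_\omega$, which gives the lower edge.
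\end{proof}

\section{Appendix}

This section contains the proofs of Lemmas~\ref{la:cross} and~\ref{la:known}.

\begin{proof}[Proof of Lemma~\ref{la:cross}]
Put $\beta_0=1/(3\ell)$ and $\beta_{k+1}=\beta_k-45L_k^{-2}$. For large $\ell$ all $\beta_k$ are at least $1/(4\ell)$. We show by induction that the number of changes of cell is at least $\beta_kr-L_k$. Blocks have diameter at most $2\ell$. So at stage $0$, a path with $j$ changes satisfies $r\le3\ell(j+1)$, as required.

For the induction step we use the notation of Section~4 and put $u=\lfloor s/4\rfloor$. First consider a path in $G\setminus F_{k+1}$ that starts at $z$ and stops when it first reaches distance $u$ from $z$. By \eqref{eq:hull}, at most one hull meets $B_u(z)$. The values of $d_S(z,\cdot)$ on that hull lie in fewer than $L$ intervals, each containing at most $2\rho+1$ integers. The remaining integers in $[0,u]$ form at most $L$ intervals, of total length at least $u-L(2\rho+2)$.

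For each such interval $[i,j]$ there is a subpath along which $d_S(z,\cdot)$ goes from $i$ to $j$ without leaving $[i,j]$. These subpaths are disjoint and avoid all hulls. So they avoid $F_k$, and the cells they visit are the same at stages $k$ and $k+1$. By the induction hypothesis, the number of changes is at least
\[
\beta_k\bigl(u-L(2\rho+2)\bigr)-L^2\ge\beta_ku-9L^{d+5}\ge\beta_{k+1}u.
\]
A path whose endpoints are at distance $r$ contains at least $r/u-1$ consecutive pieces of this kind. It therefore changes cell at least $\beta_{k+1}(r-u)\ge\beta_{k+1}r-L_{k+1}$ times.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{la:known}]
(i) Let $\mu_{x,y}$ be the spectral measure of $H_\omega$ for the pair $\one_{\{x\}},\one_{\{y\}}$, and put $w(x)=(1+|x|)^{-d-1}$. The measure $\varrho=\sum_xw(x)^2\mu_{x,x}$ is finite and has the same null sets as the spectral resolution of $H_\omega$. Let $\phi_E(x,y)$ be the density of $\mu_{x,y}$ with respect to $\varrho$. For $\varrho$-almost every $E$, the kernel $\phi_E$ is positive semidefinite, it satisfies $\sum_xw(x)^2\phi_E(x,x)=1$, and its columns are solutions at $E$. Hence some column is nonzero, and $|\phi_E(x,y)|\le1/(w(x)w(y))$.

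(ii) Let $\Pi_\omega$ be the projection onto the orthogonal complement, within $\ker(H_\omega-E)$, of the finitely supported elements of this kernel. Let $\Lambda$ be finite. Suppose that $\varphi$ lies in the range of $\Pi_\omega$ and vanishes on $\partial\Lambda$ and on all neighbors of $\Lambda$ outside $\Lambda$. Then $\one_\Lambda\varphi$ is a finitely supported element of the kernel. It is orthogonal to $\varphi$ and hence zero. So $\one_\Lambda\Pi_\omega$ has rank at most $(\Delta+1)|\partial\Lambda|$. By translation invariance,
\[
|\Lambda|\,\EE\,\Pi_\omega(\id,\id)=\EE\operatorname{tr}(\one_\Lambda\Pi_\omega\one_\Lambda)\le(\Delta+1)|\partial\Lambda|.
\]
Letting $\Lambda$ run through a F{\o}lner sequence shows that $\Pi_\omega=0$ almost surely.
\end{proof}

\end{document}
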